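\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{parag}[theorem]{}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
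\newcommand{\R}{\mathbb R}

\title{Semistable reduction in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the semistable reduction conjecture for smooth projective varieties of any dimension $d$, over any discrete valuation ring of residue characteristic $p>2^{2^{2d+8}}$. The ring may have mixed or equal characteristic, and the bound depends on nothing but $d$. The variety itself acquires a strictly semistable model after a finite extension of the ground field: it is neither altered nor blown up.

The model is produced by an algorithm of weighted blow ups with centers in the special fiber. It brings the local equations to binomial form, and the rest of the process is combinatorial.
\end{abstract}

\section*{Introduction}

From Hironaka's theorem \cite{Hir64}, Kempf, Knudsen, Mumford and Saint-Donat \cite{KKMS} deduced semistable reduction in residue characteristic zero. After a finite extension of a discretely valued field, a smooth projective variety has a regular model whose special fiber is a reduced divisor with normal crossings. The semistable reduction conjecture asks for the same statement in residue characteristic $p>0$. It holds for curves, by Deligne and Mumford \cite{DM}. In higher dimension de Jong \cite{dJ} proved it after replacing the variety by a generically finite cover.

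In characteristic $p$, resolution of singularities is known in dimension three \cite{CP}. For binomial varieties of any dimension there are the algorithms of Bierstone-Milman \cite{BM} and Blanco \cite{Bl}, and W\l odarczyk \cite{Wl20} treats the locally binomial case. Very recently Perry and Schreieder \cite{PS} sketched a proof of resolution over perfect fields whose characteristic is large with respect to the dimension. They also report an anonymous formal proof for every positive characteristic, and resolution statements in mixed characteristic are quoted in \cite{CMI}. We have not examined these proofs and we do not use them.

Resolution alone is not known to give semistable reduction. The special fiber of a regular model may have multiplicities divisible by $p$, and the base extension which removes them creates singularities that are no longer toric. As far as we know, the conjecture was open already for surfaces, even for $p$ beyond a given constant.

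Here we prove it in dimension $d$ for all $p>2^{2^{2d+8}}$ (theorem \ref{main}). Since the bound does not involve the degree of the variety, arbitrarily wild extensions of the ground field occur, and the proof has to find them.

There are two main ingredients. The first is a weighted center which is canonical in large characteristic. Weighted centers come from Abramovich-Temkin-W\l odarczyk \cite{ATW} and McQuillan \cite{McQ}, who order the weights lexicographically and work in characteristic zero. We minimize instead a steep convex function of the weights, in the spirit of Kempf \cite{Ke}, and the Cartier operator takes the place of maximal contact. The second is a finiteness theorem. A center in the special fiber has to be lifted as far as possible, as in Langton's method \cite{La}, and each improvement of the lift may need more ramification. We show that one finite extension is enough. This plays the role which Epp's theorem \cite{Epp} has for a single valuation.

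Several other tools are borrowed. Relative logarithmic centers appear in characteristic zero in \cite{ATWrel}, see also \cite{Qu}. Lifts are improved by Hironaka's vertex preparation \cite{Hir67}. Weighted blow ups are presented by torus actions as in \cite{Wl22}, and the torus is removed by the method of Abramovich-de Jong \cite{AdJ}.

Section \ref{s1} fixes the definitions. Section \ref{s2} constructs the centers in characteristic $p$, and section \ref{s3} lifts them. The algorithm \ref{alg} and the proof of theorem \ref{main} are in section \ref{s4}.

\section{Basic definitions}\label{s1}

\begin{notation}
Fix $d$, put $N=2d+1$, $n=N+3$, and let $p>2^{2^{n+4}}$ be a prime. Set $a_0=1$ and choose real numbers $a_1,\dots,a_n$, linearly independent over $\Q$, with
$$960\cdot 8^{m-1}a_{m-1}^2<a_m<1024\cdot 8^{m-1}a_{m-1}^2 .$$
By induction $\log_2a_m\le 13\cdot2^m-3m-13$, so $a_n<p$. If a vector $w\geq0$ has at most $m$ nonzero entries, ordered as $w_{(1)}\ge w_{(2)}\ge\cdots$ and completed by zeros, put
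$$|w|_m=a_mw_{(1)}+a_{m-1}w_{(2)}+\dots+a_1w_{(m)}.$$
The \emph{cost} of $w$ is $|w|=|w|_n$. It is a convex function, increasing in each entry.
\end{notation}

In sections \ref{s1} and \ref{s2}, \emph{local ring} means $F$-finite regular local ring of characteristic $p$. Fields are allowed. A \emph{frame} is a regular system of parameters.

\begin{definition}
Let $R$ be a complete local ring. A \emph{center} is a valuation
$$v_{x,w}\Big(\sum f_\alpha x^\alpha\Big)=\min\{w\cdot\alpha: f_\alpha\ne0\}$$
given by a frame $x$ and real weights $w\ge0$. It does not depend on the coefficient field, and it determines $w$ up to order. Suppose $\dim R\le n$, and write $|v|=|w|$. A center $v$ is \emph{admissible} for an ideal $I$ if $v(I)\ge1$. The \emph{cost} $\iota(I)$ is the infimum of the costs of the admissible centers, and those attaining it are \emph{optimal}. If $R$ is not complete, we put $\iota(I)=\iota(I\widehat R)$.
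\end{definition}

Thus $\iota(0)=0$, $\iota(R)=\infty$, and bad singularities have small cost.

\begin{remark}\label{basic}
(a) If $x'$ is a frame with $v_{x,w}(x_i')\ge w_i$ for all $i$, then $v_{x',w}=v_{x,w}$. Indeed the automorphism $x\mapsto x'$ maps each valuation ideal into itself, hence onto itself because $R$ is noetherian.

(b) In a fixed frame, the admissible weights form a rational polyhedron. The cost has a unique minimum on it, which is rational and has entries at most $1$. To see this, fix the order of the entries. Then the cost is linear and is not constant on any rational edge. So the set of minima consists of finitely many rational points, and it is convex.
\end{remark}

\begin{definition}
A homomorphism of local rings, not necessarily local, is \emph{separable} if it takes a $p$-basis to a part of a $p$-basis. Regular homomorphisms, such as smooth maps, localizations and completions, are separable.
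\end{definition}

\begin{lemma}\label{restr}
Let $v_{x,u}$ be admissible for $I$ and let $s\in\m\setminus\m^2$. Then $\iota(I\bmod s)\le|u|$. The inequality is strict unless $s$ can replace a member of $x$ of weight zero.
\end{lemma}

\begin{proof}
Order $u$ decreasingly and let $i$ be the last index occurring in the linear part of $s$. If $u_i=0$, replace $x_i$ by $s$ and restrict. Otherwise raise to $u_i/2$ all weights smaller than $u_i/2$. Now $s$ has value at least $u_i$, so we can again replace $x_i$ by $s$ and restrict. Let $j\ge i$ be the last index with $u_j>u_i/2$. In the ordered list of weights, the first $j$ entries have not increased and their sum has dropped by at least $u_i/2$. Each later entry has increased by at most $u_i/2$. Since $a_m>a_1+\dots+a_{m-1}$, the cost has dropped.
\end{proof}

\begin{parag}\label{limit}
Let $R_i=k_i[[x]]$ be complete local rings of the same dimension, with $[k_i:k_i^p]$ bounded. Fix an ultrafilter on the indices. The completion of the ultraproduct of the $R_i$ is the local ring $k^*[[x]]$, where $k^*$ is the ultraproduct of the $k_i$. Centers $v_i$ with weights in $[0,1]$ have a limit $v$, given by the ultraproduct of the frames and the limit of the weights. If $v_i(f_i)\ge1$ for all $i$, then $v((f_i))\ge1$, as one checks coefficient by coefficient.
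\end{parag}

\section{Optimal centers in characteristic $p$}\label{s2}

\subsection{The main inequality}

The next proposition is the only place where the size of $p$ matters.

\begin{proposition}\label{key}
Let $m\le n$ and let $\varphi:R\to R'$ be a separable homomorphism of complete local rings, with $\dim R\le m$. Let $v'$ be a center of $R'$ with weights $u_1\ge u_2\ge\cdots$, at most $m$ of them nonzero. Put $\nu=v'\circ\varphi$, and let $D$ be the minimum, over the frames $x$ of $R$, of
$$D(x)=\sum u_i-\sum\nu(x_j).$$
Then $D\ge0$, and $R$ has a center $\eta\ge\nu$ with $|\eta|_m\le|u|_m-6^{-m}D$. If $D=0$, then $\nu$ is a center with the same nonzero weights as $v'$.
\end{proposition}

\begin{proof}
We omit $\varphi$ from the notation, and $q$ denotes a power of $p$.

\emph{Step 1: differential operators.} Complete a frame $x$ by units to a $p$-basis of $R$, and then to a $p$-basis $\Gamma$ of $R'$. Let $\Gamma'$ be a $p$-basis of $R'$ formed by a frame $x'$ of $v'$ and units. Their Jacobian matrix is invertible, so the $j$-th largest of the numbers $\nu(x_i)$ is at most $u_j$. Hence $D(x)\ge0$, and $D(x)$ takes finitely many values.

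Write $h=\sum_{0\le a_\gamma<q}h_a^q\Gamma^a$ and $C_q(h)=h_0$, and define $C_q'$ in the same way from $\Gamma'$. The map $C_q$ and the Hasse derivatives $\partial_{x_j}^{(i)}$ preserve $R$. Clearly $v'(C_q'h)\ge v'(h)/q$. The matrix expressing $d\log\Gamma$ in terms of $d\log\Gamma'$ has entries of nonnegative value, and its determinant $\Delta$ has value $D(x)$. The Cartier operator on top forms does not depend on the $p$-basis, which means $\Delta\, C_q(h)=C_q'(\Delta h)$. From this and Cramer's rule,
\begin{equation}\label{e1}
v'(C_qh)\ge v'(h)/q-D(x),\qquad v'(\gamma\partial_\gamma h)\ge v'(h)-D(x)\quad(\gamma\in\Gamma).
\end{equation}
Applied to $h\Gamma^{-a}$, the first inequality gives $v'(h_a^q\Gamma^a)\ge v'(h)-qD(x)$. Since $\gamma^q\partial_\gamma^{(q)}h=\sum(\gamma\partial_\gamma h_a)^q\Gamma^a$, the operator $\gamma^q\partial^{(q)}_\gamma$ lowers values by at most $2qD(x)$. Also, any differential operator of order $i$ lowers values by at most $iu_1$. Writing $i$ in base $p$, we find that $\partial_{x_j}^{(i)}$ lowers $\nu$ by at most $i\omega_j$, where
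$$\omega_j=\min\{u_1,\ \nu(x_j)+2D(x)\}.$$
This has the following consequence.
\begin{itemize}
\item[$(*)$] An inequality $\nu\le v_{x,w}$ remains true if some of the $w_j$ are replaced by $\omega_j$. The inequality $\nu\le v_{x,\omega}$ always holds.
\end{itemize}
Indeed, let $x^{\alpha'+\alpha''}$ occur in $f$, where $\alpha'$ is the part of the exponent in the chosen variables. Then $x^{\alpha''}$ occurs in $\partial^{(\alpha')}f$, so $\nu(f)\le\omega\cdot\alpha'+w\cdot\alpha''$.

If $D(x)=0$, then $(*)$ shows that $\nu$ is the center with weights $\nu(x_j)$, and we are done. This includes $m=0$. Assume now $D>0$, use induction on $m$, and put
$$\epsilon=(64\cdot6^{m-1}a_{m-1})^{-1},\qquad\delta=\epsilon D,\qquad\delta_0=\delta/(m+2).$$
Note that $a_m\delta_0\ge5a_{m-1}D$, $\ p>1/\epsilon>m+2$ and $\delta<u_1$.

\emph{Step 2: the case $\nu\le(u_1-\delta_0)\ord$.} Take $x$ with $D(x)=D$. By $(*)$ the weights $\min\{u_1-\delta_0,\omega_j\}$ define a center $\eta\ge\nu$, and
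$$|\eta|_m\le|u|_m-a_m\delta_0+4a_{m-1}D\le|u|_m-D.$$

\emph{Step 3: a projection.} In the remaining case $\nu(f)>(u_1-\delta_0)\ord f$ for some $f\neq0$. Replacing $f$ by a power, assume $(m+1)q\le\ord f<(m+2)q$. Write its initial form as $\sum_{0\le a_i<q}H_a(x^q)x^a$, take $a$ maximal with $H_a\ne0$, and replace $f$ by $\partial^{(a)}f$. Now the initial form is $H_a(x^q)$, with $1\le\deg H_a\le m+1$, and $\nu(f)>(u_1-\delta)\ord f$.

Since $p>m+2$, there is a vector $(t_\gamma)\in\mathbb F_p^\Gamma$ such that $H_a(t_x)\ne0$ and $\sum t_\gamma\partial_\gamma x_1'$ is a unit. After a linear change of $x$ over $\mathbb F_p$, and after subtracting multiples of $x_1$ from the other members of $\Gamma$, this derivation is $\partial_{x_1}$. Let $\Gamma_1=\Gamma\setminus\{x_1\}$. Then $(x_1',\Gamma_1)$ is a $p$-basis of $R'$. Let $B'$ be the common kernel of its Hasse derivatives in $x_1'$, and let $B\subset R$ be that of the Hasse derivatives in $x_1$. Taylor's formula gives $R=B[[x_1]]$ and $R'=B'[[x'_1]]$, and $\varphi$ induces a separable map $B\to B'$.

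There is $g\in B'$ such that $z=x_1+g$ is a unit times $x_1'$. As $u_1$ is the largest weight, remark \ref{basic}(a) shows that $v'|_{B'}$ is a center with weights $u'=(u_2,u_3,\dots)$, and that
$$v'\Big(\sum h_iz^i\Big)=\min\,(v'(h_i)+iu_1)\qquad(h_i\in B').$$
Let $D_B$ and $\eta_B$ be given by induction for $B\to B'$, and let $y$ be a frame of $B$ with $D(y)=D_B$.

\emph{Step 4: approximation of $g$.} By Weierstrass preparation we may take $f$ monic in $x_1$, of degree $\ord f$. For a new large $q$, a power of $f$ times a bounded power of $x_1$ is monic of degree $2q-1$ and has value at least $(2q-1)(u_1-\delta)$. Applying $\partial_{x_1}^{(q-1)}$ we get an element $x_1^q+b_0$, with $b_0\in B$, of value at least $q(u_1-2\delta)$. So $v'(b_0-g^q)\ge q(u_1-2\delta)$. Use (\ref{e1}) for the frame $y$, and put $b_1=C_{q/p}(b_0)$, $b_2=C_q(b_0)$. Then
$$v'(b_1-g^p)\ge p(u_1-2\delta)-D_B,\qquad v'(b_2-g)\ge u_1-2\delta-D_B.$$
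The frame $(x_1+b_2,y)$, or $(x_1,y)$ if $b_2$ is a unit, shows that $D\le2\delta+2D_B$. Hence $D\le3D_B$. Define $\theta$ by $\theta u_1=u_1-2\delta-2D_B/p$. Since $D_B\le mu_1$,
$$(1-\theta)u_1\le8\epsilon D_B\le u_1/2.$$

Derivations kill $g^p$, so (\ref{e1}) gives $\eta_B(\gamma\partial_\gamma b_1)\ge\nu(\gamma\partial_\gamma b_1)\ge p\theta u_1$ for all members $\gamma$ of the $p$-basis of $B$. By the chain rule, the same bound for $\eta_B$ holds in a $p$-basis containing a frame of $\eta_B$. Expanding $b_1$ in that basis we obtain $h\in B$ with $\eta_B(b_1-h^p)\ge p\theta u_1$.

\emph{Step 5: the center.} The element $T=x_1^p+b_1=z^p+(b_1-g^p)$ has positive value, so $b_1$ and $h$ are not units. Let $\eta$ be the center of $B[[x_1+h]]$ which is $\eta_B/\theta$ on $B$ and gives $x_1+h$ the weight $u_1$. Then $\eta(T)\ge pu_1$.

We check that $\eta\ge\nu$. Let $F\in R$ have value $\nu(F)=\lambda$, and write $F^p=\sum F_iT^i$ with $F_i\in B$. A long enough partial sum has value $p\lambda$. It equals $\sum F_j'z^{pj}$ with $F_j'\in B'$ and
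$$v'(F_j')\ge\max\{0,\ p(\lambda-ju_1)\}\ge p\theta(\lambda-ju_1).$$
Substituting $z^p=T-(b_1-g^p)$ gives $\nu(F_i)\ge p\theta(\lambda-iu_1)$. So $\eta(F_iT^i)\ge p\lambda$ for every $i$, and $\eta(F)\geq\lambda$.

By $(*)$ we can lower the weights of $\eta$ so that none exceeds $u_1$. As $|\eta_B|_{m-1}\le2a_{m-1}u_1$, we then have
$$|\eta|_m\le a_mu_1+|\eta_B|_{m-1}+32\epsilon a_{m-1}D_B\le|u|_m-\tfrac12\,6^{1-m}D_B\le|u|_m-6^{-m}D.\qedhere$$
\end{proof}

\begin{corollary}\label{semi}
Let $\varphi:R\to R'$ be a separable homomorphism of local rings of dimension at most $n$, and let $I\subset R$ be an ideal.
\begin{enumerate}
\item $\iota(IR')\ge\iota(I)$, with equality if $\varphi$ is local.
\item If the rings are complete, $v'$ is admissible for $IR'$ and $|v'|\le\iota(I)$, then $v'\circ\varphi$ is an optimal center for $I$, with the same nonzero weights.
\end{enumerate}
\end{corollary}

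\begin{proof}
For complete rings, (2) and the inequality in (1) follow from proposition \ref{key}. A local map extends to the completions and takes a frame to part of a frame, which gives the equality. For a localization $R\to R_\p$, use a prime of $\widehat R$ over $\p$. The general case is a composition of these two.
\end{proof}

\subsection{Existence and uniqueness}

When the variables of $\kappa[[x]]$ have degrees in a lattice, we call a center \emph{homogeneous} if its valuation ideals contain the homogeneous components of their elements. It then has a homogeneous frame: choose suitable components of the members of a frame and apply remark \ref{basic}(a).

\begin{theorem}\label{opt}
Let $I$ be a proper ideal of a complete local ring $R=\kappa[[x]]$ of dimension at most $n-1$.
\begin{enumerate}
\item There is a unique optimal center $v=v_{x,w}$, for a suitable frame $x$. It is homogeneous for any grading in which $I$ has homogeneous generators.
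\item The center $v$ is also optimal for the ideal $J$ generated by the components of $w$-degree $1$ of the elements of $I$.
\item The numbers $\iota(I)$, for all $R$ and $I$, contain no infinite strictly increasing sequence.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the limit \ref{limit} of a minimizing sequence of centers. By corollary \ref{semi}(2) its restriction to $R$ is an optimal center $v$. Suppose $I$ has homogeneous generators. Extend $v$ to $\kappa(\tau)[[x]]$ and compose with the automorphism $x_i\mapsto\tau^{\deg x_i}x_i$. The restriction to $R$ takes $f$ to the minimum of $v$ on the components of $f$. By the same corollary it is an optimal center, and it is homogeneous.

(2) Otherwise $J$ has a homogeneous admissible center with weights $w'$ and $|w'|<|w|$. Its homogeneous frame is also a frame of $v$. In it the weights $(1-\theta)w+\theta w'$ are admissible for $I$ when $\theta>0$ is small, and they cost less than $w$.

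For uniqueness, let $v'$ be another optimal center and let $\ell$ be a common denominator of the $w_i$. Consider the separable map
$$\varphi:\kappa[[s,z]]\to\kappa((s))[[x]],\qquad z_i\mapsto s^{-\ell w_i}x_i,$$
and the ideal $I_1$ generated by the elements $s^{-\ell}f(s^{\ell w}z)$, $f\in I$. It reduces to $J$ modulo $s$, so $\iota(I_1)\ge|w|$ by (2) and lemma \ref{restr}. Extend $v'$ trivially on $\kappa((s))$. By corollary \ref{semi}(2), $v'\circ\varphi$ is a center with the nonzero weights of $v'$. It is homogeneous for $\deg s=-1$, $\deg z_i=\ell w_i$. A homogeneous frame consists of a unit times $s$ and of elements $s^{-\ell w_i}\tilde x_i$, where $\tilde x$ is a frame of $R$ with $v(\tilde x_i)\ge w_i$. By remark \ref{basic}(a), $\tilde x$ is a frame of both $v$ and $v'$. By remark \ref{basic}(b), $v=v'$.

(3) Each $\iota(I)$ is the minimum in remark \ref{basic}(b) for a monomial ideal. In any infinite sequence of monomial ideals, some member contains a later one \cite{Mac}, and the later one does not have a larger minimum.
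\end{proof}

\begin{lemma}\label{generic}
Let $I$ be an ideal on a scheme $S$ smooth over a perfect field of characteristic $p$, and let $\zeta\in S$ have codimension at most $n-1$. The points $y\in\overline{\{\zeta\}}$ with $\dim\cO_{S,y}\le n-1$ and $\iota(I_y)<\iota(I_\zeta)$ are not dense in $\overline{\{\zeta\}}$.
\end{lemma}

\begin{proof}
Otherwise take an ultrafilter on these points containing the traces of all dense open subsets. Form the limit \ref{limit} of the rings $\widehat\cO_{S,y}$ and of their optimal centers. The map from $\cO_{S,\zeta}$ to the limit is local. It is separable, because \'etale coordinates on $S$ and their dual derivations pass to the limit. By theorem \ref{opt}(3) the limit center costs less than $\iota(I_\zeta)$. This contradicts corollary \ref{semi}.
\end{proof}

\subsection{Rigidity}

Fix rational weights $w_1,\dots,w_e\in(0,1]$, with $e\le N$ and common denominator $\ell$, and grade the variables $x_1,\dots,x_e$ by $w$. Put
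$$d_\alpha=1-w\cdot\alpha,\qquad d_{i\beta}=w_i-w\cdot\beta .$$
For a ring $R$, let $G(R)$ be the group of substitutions
$$g:\ x_i\mapsto x_i+\sum_{d_{i\beta}>0}g_{i\beta}x^\beta,\qquad g_{i\beta}\in R.$$
Give $g_{i\beta}$ the weight $d_{i\beta}$. Then the group law is isobaric, and the coefficient of $x^\alpha$ in $x^{\alpha'}\circ g$ is isobaric of weight $w\cdot\alpha'-w\cdot\alpha$.

\begin{definition}
A tuple $J$ of polynomials over a local ring $R$, homogeneous of degree $1$, is \emph{stable} if the center of $\widehat R[[x]]$ with weights $w$ on $x$ and $0$ on $\widehat R$ is optimal for $J$. A \emph{deformation} $H$ of $J$ is obtained by adding terms of degree less than $1$. It is \emph{solvable} over $R$ if $H\circ g=J$ for some $g\in G(R)$.
\end{definition}

By corollary \ref{semi}, stability is preserved by separable homomorphisms.

\begin{lemma}\label{rigid}
Let $J$ be stable over $R$, with $\dim R+e\le n-2$, and let $H$ be a deformation of $J$.
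\begin{enumerate}
\item If $J\circ g=J$, then $g=1$.
\item If $H$ has cost at most $|w|$ at a prime $\p$ of $R[x]$, then $H$ has a solution $g\in G(R)$, and $\p$ lies on the section $x=g(0)$.
\item If $H$ is solvable over a field separable over $R$, then it is solvable over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogenize with a variable $\tau$ of degree $1/\ell$. In (1), the homogenized $g$ preserves the optimal center of $J$ in $\widehat R[[x,\tau]]$. There $\tau$ has weight zero, so $g=1$.

We first prove (2) with $g\in G(\widehat R)$. The homogenized tuple $H^h$ has cost at least $|w|$ in $\widehat R[[x,\tau]]$, by lemma \ref{restr}. It has cost at most $|w|$ at a prime of this ring over the homogenization of $\p$. By corollary \ref{semi}(2), its optimal center has cost $|w|$, and the parameters of positive weight lie in that prime. This center has a homogeneous frame, which by lemma \ref{restr} may be taken to contain $\tau$ with weight zero. Modulo $\tau$ it is the optimal center of $J$. So, after a graded substitution, its parameters of positive weight are polynomials $x_i'\equiv x_i\bmod\tau$ of degree and weight $w_i$. Being admissible and of degree $1$, the tuple $H^h$ equals $J(x')$. Put $\tau=1$.

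In (3), $H$ has cost at most $|w|$ at the point $x=g(0)$ over the given field, hence at its image in $\Spec\Frac(R)[x]$. By what we have proved, $H$ is solvable both over $\Frac R$ and over $\widehat R$. The two solutions agree by (1), so they lie in $G(R)$. Taking the field $\Frac\widehat R$ in (3) completes (2).
\end{proof}

\section{Lifting of centers}\label{s3}

From now on $K$ is a complete discretely valued field with algebraically closed residue field $k$ of characteristic $p$. Let $C$ be its algebraic closure, with valuation $\val:C^\times\to\Q$ and valuation ring $\cO$. Fix a multiplicative section $a\mapsto\pi^a$ of $\val$. The letters $K',K''$ denote finite extensions of $K$ in $C$.

\subsection{Lifting over a discrete valuation ring}

Let $L$ be a field with a real valuation. For a tuple $f=\sum f_\alpha x^\alpha$ over $L$ and for $g\in G(L)$, define the \emph{levels}
$$\lev f=\min_{d_\alpha>0}\frac{\val f_\alpha}{d_\alpha},\qquad\lev g=\min\frac{\val g_{i\beta}}{d_{i\beta}}.$$
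We use them in two situations.
\begin{itemize}
\item[(a)] $f$ consists of power series over a complete discrete valuation ring $V$, and all levels considered are positive.
\item[(b)] $f$ consists of polynomials of degree at most $1$, with integral coefficients in degree $1$.
\end{itemize}
Let $J$ be the reduction of the part of degree $1$ of $f$. We assume that $J$ is stable over the fraction field of the graded ring $\gr L$. Let $\xi_r$ be the Gauss valuation with $\xi_r(x_i)=rw_i$. Then $\lev f\ge r$ means $\xi_r(f)\ge r$, and in that case the initial form $\ini_rf$ in value $r$ is a deformation of $J$ over $\gr L$. If $\lev g\ge r$, then $g$ preserves $\xi_r$ and $\ini_r(f\circ g)=\ini_rf\circ\ini_rg$.

\begin{lemma}\label{compare}
If $\lev f\ge r$ and $\lev(f\circ g)\ge r$, then $\lev g\ge r$. If moreover $\lev(f\circ g)>r$, then $\ini_rg$ solves $\ini_rf$.
\end{lemma}

\begin{proof}
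If $r_0=\lev g<r$, the initial forms in value $r_0$ give $J\circ\ini_{r_0}g=J$ with $\ini_{r_0}g\ne1$. This contradicts lemma \ref{rigid}(1). For the second assertion take initial forms in value $r$.
\end{proof}

\begin{remark}\label{normal}
In case (a), let $x'$ be any lift to $V[[x]]$ of a frame of the center $v_{x,w}$ of the special fiber. By successive approximation, the substitution expressing $x$ in terms of $x'$ is $g\circ g'$, where $\lev g>0$ and $g'_i$ has only terms of degree at least $w_i$. The factor $g'$ preserves all the $\xi_r$. So lemma \ref{compare} compares arbitrary lifts of the center.
\end{remark}

\begin{theorem}\label{finite}
Let $V$ be a complete discrete valuation ring over $\cO_K$, with the same uniformizer, whose residue field $\kappa$ is finitely generated over $k$. Let $f$ be as in (a). Suppose that the numbers $\lev(f\circ g)$, for all $K'$ and all $g\in G(V\otimes\cO_{K'})$ of positive level, are bounded. Then their supremum is attained.
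\end{theorem}

\begin{proof}
\emph{Step 1: reduction to characteristic $p$.} Let $r_\infty$ be the supremum and $r_1=\lev f$. Let $\epsilon>0$ be smaller than $r_1/\ell$ and than the value of a uniformizer of $K$. Choose $g$ such that $r_0=\lev(f\circ g)$ satisfies $r_0\ge r_1$ and $r_0>r_\infty-\epsilon$, and put
$$f'=\pi^{-r_0}(f\circ g)(\pi^{r_0w_1}x_1,\dots,\pi^{r_0w_e}x_e).$$
By lemma \ref{compare} we have to maximize $\lev(f'\circ\gamma)$ over the elements $\gamma$ of $G$ with integral coefficients. These levels are less than $\epsilon$, so they can be computed modulo elements of value at least $\epsilon$.

The coefficient ring then becomes $\kappa\otimes_k\cO/\pi^\epsilon$. The terms of $f'$ of degree greater than $1$ vanish in it. The part of degree $1$ is $J$, because $\lev g\ge r_1$. Over an extension $K''$ with uniformizer $t$ the coefficient ring is a quotient of $\kappa[t]$. So we may regard $f'$ as a tuple $J+f_-$ over $\kappa[t]$, with $f_-$ of degree less than $1$, and $\gamma$ as an element of $G(\kappa[t])$. The coefficients of $J+f_-$ lie in $W_0[t]$, for a finite dimensional $k$-subspace $W_0\subset\kappa$ which does not depend on $K''$.

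We claim that there is a finite dimensional $W\subset\kappa$, also independent of $K''$, such that any level $r$ reached over $K''$ is reached by some $\gamma$ with coefficients in $W[t]$.

\emph{Step 2: location of the poles.} Fix a normal projective model of $\kappa$. Call a prime divisor $E$ \emph{good} if $W_0\subset\cO_E$ and $J$ is stable over $\cO_E$. By lemma \ref{generic}, all but finitely many are good. Let $R$ be the intersection of the good $\cO_E$.

Start from $\gamma=1$. While $r'=\lev(f'\circ\gamma)<r$, lemma \ref{compare} solves $\ini_{r'}(f'\circ\gamma)$ by a substitution whose coefficients are monomials in $t$. By lemma \ref{rigid}(3), applied at $t=1$, they lie in $R[t]$. Composing $\gamma$ with this substitution raises the level. The levels over $K''$ are discrete, so we reach $\gamma\in G(R[t])$ with $\lev(f'\circ\gamma)\ge r$.

Multiplying $\gamma$ on the right by elements of $G(R[t])$ of level at least $r$ keeps this inequality. Doing so by increasing $d_{i\beta}$, we arrange that only powers $t^j$ with $\val t^j<rd_{i\beta}$ occur in $\gamma_{i\beta}$.

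\emph{Step 3: order of the poles.} Let $E$ be one of the other divisors. Extend $\ord_E$ to $\kappa(t)$ by taking the minimum over the coefficients, and let $\lev_E$ be the corresponding level. There is a constant $c_E$ such that
\begin{equation}\label{e2}
\lev_E(J\circ\gamma)\le\lev_E\gamma+c_E\qquad\text{for all }\gamma\in G(\kappa(t)).
\end{equation}
To prove it, let $\varpi$ be a uniformizer for $\ord_E$. Multiplying each $\gamma_{i\beta}$ by $\varpi^{\ell d_{i\beta}}$ adds $\ell$ to both levels. So we may assume $0\le\lev_E\gamma<\ell$, and then $\gamma$ is integral and $\gamma\not\equiv1\bmod\varpi^\ell$. By lemma \ref{rigid}(1), the equations $J\circ\gamma=J$ have only the solution $1$ in the completion. By Greenberg's theorem \cite{Gr}, every solution modulo a fixed high power of $\varpi$ is congruent modulo $\varpi^\ell$ to an exact one. This bounds $\lev_E(J\circ\gamma)$ and proves (\ref{e2}). The constant does not involve $K''$.

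Return to the $\gamma$ of step 2, and let $d_\alpha>0$. The coefficient of $x^\alpha$ in $J\circ\gamma$ is isobaric of weight $d_\alpha$, so it contains only powers $t^j$ with $\val t^j<rd_\alpha$. The coefficient of $x^\alpha$ in $f'\circ\gamma$ contains none of these powers. Hence the first one is, up to sign, a truncation of the coefficient of $x^\alpha$ in $f_-\circ\gamma$. In the latter, $\gamma$ enters with weight at most $d_\alpha-1/\ell$. Let $\ord_E\ge-c_0$ on $W_0$, with $c_0\ge0$, and suppose $\lambda=\lev_E\gamma<0$. We get
$$-\ell c_0+(1-1/\ell)\lambda\le\lev_E(J\circ\gamma)\le\lambda+c_E.$$
Thus $\lambda\ge-\ell(\ell c_0+c_E)$. The poles are bounded, and the claim follows.

\emph{Step 4.} It remains to maximize over the $\gamma$ with coefficients in $W\otimes_k\cO/\pi^\epsilon$. In a basis of $W$, the level is a function on some $\cO^M$ of the form $\min\{\epsilon,\val(P_1)/d_1,\dots,\val(P_s)/d_s\}$, with polynomials $P_j$ and positive rationals $d_j$. It is everywhere less than $\epsilon$. On the rational domain where the $j$-th quotient is the least, apply the maximum modulus principle \cite[6.2.1]{BGR} to $1/P_j$. So the maximum is attained.
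\end{proof}

\subsection{Lifting over a polytope}

Let $\Pi\subset\R^h$ be a rational polytope. We identify a \emph{monomial} $\pi^a\chi^m$, with $a\in\Q$ and $m\in\Z^h$, with the affine function $\mu\mapsto a+\langle m,\mu\rangle$. Let $\cO[\Pi]$ be the $\cO$-algebra spanned by the monomials which are nonnegative on $\Pi$. After a finite extension of $K$ the vertices have coordinates in $\val K^\times$. Then $\cO[\Pi]=\cO_K[\Pi]\otimes\cO$, where $\cO_K[\Pi]$ is a normal toric algebra with reduced special fiber. The orbits in this fiber correspond to the faces of $\Pi$.

A \emph{chart} is a smooth morphism to $\Spec\cO_K[\Pi]$, and the \emph{strata} are the preimages of these orbits. They are smooth over $k$. Locally, the monomials are up to units the functions invertible on the generic fiber \cite[(11.6)]{Ka}. So monomials and strata do not depend on the chart.

Let $A$ be the local ring of a scheme with a chart, at a point of codimension at most $N$ in the special fiber. Replacing $\Pi$ by a face, we assume that the point lies over the closed orbit and that $\dim\Pi=h$. Let $S$ be the local ring of the stratum. The \emph{cost} of an ideal $I\subset A$ is by definition $\iota(IS)$.

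\begin{lemma}\label{strata}
The cost of $I$ at any prime of the special fiber of $A$, or of $\widehat A$, is at least its cost at the closed point.
\end{lemma}

\begin{proof}
Pull back a toric resolution of the closure of the orbit below the prime. This resolves the closure of its stratum by a proper morphism, so the prime specializes to a point over the closed point. There the toric boundary has normal crossings, and its smallest stratum is the product of $\Spec S$ with a torus. Apply corollary \ref{semi}(1) and lemma \ref{restr}.
\end{proof}

Put $c=d+1$, and let $\Phi$ be the cost of the vector with $c$ entries equal to $1$. For the rest of this section we assume that \emph{$V(I)$ is smooth of codimension $c$ on the generic fiber, and $\iota(IS)<\Phi$}. Let $f$ be a tuple of generators of $I$. Let $v$ be the optimal center of $I\widehat S$, with nonzero weights $w_1,\dots,w_e$. Fewer than $c$ of them are equal to $1$.

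\begin{definition}
A \emph{lift} over $K'$ is a tuple $x$ in $\widehat A\otimes\cO_{K'}$ which restricts to the members of positive weight of a frame of $v$. Put $Z=\widehat S/(x)$. For $\mu\in\Pi$ and $r\ge0$, let $\xi_{\mu,r}$ be the monomial valuation which gives a monomial its value at $\mu$ and gives $x_i$ the value $rw_i$. Define
$$\rho_x(\mu)=\sup\{r:\xi_{\mu,r}(I)\ge r\}.$$
\end{definition}

The function $\rho_x$ is the minimum of the affine functions $M/d_\alpha$, where $Mx^\alpha$ runs over the terms of $f$ with $M$ a monomial and $d_\alpha>0$. Finitely many of them suffice. So $\rho_x$ is concave, positive on the interior of $\Pi$, and has slopes in $\frac1{\ell!}\Z^h$. It is finite by lemma \ref{ray} below. A \emph{piece} of $\rho_x$ is an affine function $q$ whose \emph{domain} $\{q=\rho_x\}$ has nonempty interior.

For $\mu$ interior, take the initial form of $f$ for $\xi_{\mu,\rho_x(\mu)}$ in value $\rho_x(\mu)$, and put $\pi=1$. The result $H_\mu$ is a deformation over $Z[\chi^{\pm1}]$ of the initial form $J$ of $f$ for $v$. This $J$ is stable over $Z$ by theorem \ref{opt}(2). Inside the domain of a piece $q$ the tuple $H_\mu$ is constant, and we call it $H_q$.

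\begin{definition}
A piece $q$ is \emph{solvable} if $H_q$ is solvable over $\Frac Z[\chi^{\pm1}]$. By lemma \ref{rigid} the solution $g$ is unique and lies over $Z[\chi^{\pm1}]$. By uniqueness it respects the grading of $H_q$ by $\chi$. So a nonzero $g_{i\beta}$ is an element of $Z$ times $\chi^m$, where $\pi^a\chi^m$ is the monomial $d_{i\beta}q$. We call $q$ \emph{$K'$-solvable} if all these exponents $a$ lie in $\val K'^\times$. A lift is \emph{prepared} if it has no solvable piece. A lift over $K'$ is \emph{$K'$-prepared} if it has no $K'$-solvable piece.
\end{definition}

\begin{parag}\label{prep}
To \emph{solve} a piece $q$, restore the powers of $\pi$ in $g$, lift the coefficients, and replace $x$ by $g^{-1}(x)$. If $x$ is defined over $K'$ and $q$ is $K'$-solvable, this can be done over $K'$. The function $\rho_x$ does not decrease, and it increases inside the domain of $q$. Any other piece $q'$ remains a piece, with the same $H_{q'}$.

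Over $K'$, only finitely many possible pieces are below a given bound at a fixed interior point. Always solve a $K'$-solvable piece which is least at this point. No piece is solved twice, so the lifts converge. A piece of the limit is a piece at all late stages, with the same initial form. Hence the limit is $K'$-prepared.
\end{parag}

\begin{parag}\label{loc}
Let $\mu\in\Pi$ be rational with $\rho_x(\mu)>0$. Enlarge $K$ so that $x$ is defined over $K$ and $\mu$ has coordinates in $\val K^\times$. The special fiber of $\widehat A\otimes_{\cO_K[\Pi]}\cO_K[\{\mu\}]$ is a torus bundle over a stratum. Complete this ring at the generic point of the locus $x=0$ in that fiber. We get a ring $V[[x]]$, where $V$ has the same uniformizer as $K$, and there $\rho_x(\mu)=\lev f$. By lemma \ref{strata} the weights $w$ are still optimal on the special fiber, so we are in situation (a). If $\mu$ is interior, the residue field of $V$ is $\Frac Z[\chi^{\pm1}]$ and the initial form of $f$, at $\pi=1$, is $H_\mu$.
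\end{parag}

\begin{lemma}\label{face}
In \ref{loc}, suppose that the initial form of $f$ in value $\rho_x(\mu)$, at $\pi=1$, has a solution $g$ over the residue field $L$ of $V$. Then every piece $q$ with $q(\mu)=\rho_x(\mu)$ is solvable. The coefficient $(i,\beta)$ of its solution vanishes whenever $g_{i\beta}=0$.
\end{lemma}

\begin{proof}
Take a very general point $\mu'$ in the domain of $q$. Give $L$ the monomial valuation $\chi^m\mapsto\langle m,\mu'-\mu\rangle$, whose graded ring is $\Frac(Z)[\chi^{\pm1}]$. For this valuation the given tuple has level $q(\mu')-q(\mu)$ and initial form $H_q$. Apply lemma \ref{compare} in situation (b).
\end{proof}

\begin{lemma}\label{ray}
Let $\mu\in\Pi$ be rational with $\rho_x(\mu)>0$. There are $r_\mu\in\Q$ and a finite extension $K_\mu$ with the following property. Every lift $x'$ obtained from $x$ by the operations \ref{prep} has $\rho_{x'}(\mu)\le r_\mu$, and equality holds if $x'$ is $K'$-prepared for some $K'\supset K_\mu$.
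\end{lemma}

\begin{proof}
These operations change $x$ by monomials which are positive at $\mu$. So they do not move the point used in \ref{loc}. Take the image of this point in $\Spec A\otimes_{\cO_K[\Pi]}\cO_K[\{\mu\}]$. By corollary \ref{semi} and theorem \ref{opt}, the optimal center at the image extends to the one in \ref{loc}, which has no zero weights. Hence the completed local ring at the image is $V_0[[x^0]]$, where $x^0$ lifts a frame of this center. We may choose $V\supset V_0$. The residue field $\kappa$ of $V_0$ is finitely generated over $k$, and that of $V$ is separable over $\kappa$.

The levels of $f$ over $V_0$ and its extensions are bounded. Indeed, by smoothness of the generic fiber, some $\pi^a$ lies in the ideal generated by $f$ and by the $c\times c$ minors of its Jacobian matrix. Compute the minors in coordinates in which $f$ has level at least $r$, using the derivations in these coordinates and those of $V_0$. All entries have $\xi_r\ge r/\ell$, except those for the variables of weight $1$. There are fewer than $c$ such variables, so $a\ge r/\ell$.

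Theorem \ref{finite} gives coordinates of maximal level $r_\mu$, over some $K_\mu$. Their initial form at $\pi=1$ is not solvable over $\kappa$, since a solution would raise the level after a further extension. By lemma \ref{rigid}(3), lemma \ref{compare} and remark \ref{normal}, the level $r_\mu$ is maximal over $V$ and its extensions too.

Let $x'$ be defined over $K'\supset K_\mu$, with $r=\rho_{x'}(\mu)<r_\mu$. By lemma \ref{compare} its initial form is solved by the initial form of a substitution over $V\otimes\cO_{K'}$. So the coefficient $(i,\beta)$ of the solution vanishes unless $rd_{i\beta}\in\val K'^\times$. Take a piece $q$ of $\rho_{x'}$ with $q(\mu)=r$. It is solvable by lemma \ref{face}. Each monomial $d_{i\beta}q=\pi^a\chi^m$ in its solution has $a=rd_{i\beta}-\langle m,\mu\rangle\in\val K'^\times$. So $x'$ is not $K'$-prepared.
\end{proof}

For a lift $x$ and $a\in\frac1\ell\Z$, let $F^a$ be the ideal generated by the products $Mx^\alpha$, where the monomial $M\in\cO[\Pi]$ satisfies $M\ge(a-w\cdot\alpha)\rho_x$ on $\Pi$. Then $I\subset F^1$.

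\begin{theorem}\label{lift}
Prepared lifts exist. They are exactly the lifts $x$ with $\rho_x\ge\rho_{x'}$ for all lifts $x'$, and they all define the same filtration $F^\bullet$.
\end{theorem}

\begin{proof}
Construct finite extensions $K_1\subset K_2\subset\cdots$, whose value groups exhaust $\Q$, and $K_j$-prepared lifts, each obtained from the previous one by \ref{prep}. Their functions $\rho_j$ increase. By lemma \ref{ray} we can choose the fields so that $\rho_j(\mu)$ is eventually constant for every rational $\mu$. The $\rho_j$ are concave, nonnegative and bounded at an interior point. So they are uniformly bounded, and they have a limit $\rho$.

We first show that $\rho_j(\mu)$ is eventually constant for every real $\mu\in\Pi$. Let $\Pi_0$ be a small rational polytope around $\mu$ in the open face containing it. On $\Pi_0$ the $\rho_j$ are uniformly Lipschitz. Their slopes lie in a lattice, so only finitely many occur. Hence $\rho$ is piecewise affine on $\Pi_0$, with rational slopes and with rational values at rational points. Its domains of linearity are therefore rational polytopes. For large $j$ we have $\rho_j=\rho$ at their vertices, and by concavity on all of $\Pi_0$.

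Now fix $\mu$, and $j_0$ with $\rho_{j_0}(\mu)=\rho(\mu)$. The affine functions $q\ge\rho_{j_0}$ with $q(\mu)=\rho(\mu)$ form a face of a rational polyhedron. On this face the constant term is determined by the linear part, so it is a rational affine function of it. The face contains every piece of every $\rho_j$, $j\ge j_0$, whose domain contains $\mu$. Hence the constant terms of these pieces have bounded denominators. For large $j$, such a piece is solvable only if it is $K_j$-solvable, so it is not solvable. Thus domains of unsolvable pieces cover a neighborhood of $\mu$, and this persists for larger $j$. By compactness they eventually cover $\Pi$, and the lift is prepared.

Let $x$ be prepared and let $x'$ be any lift. Apply lemma \ref{compare} in \ref{loc}, at rational points $\mu$ inside the domains of the pieces of $\rho_x$. It gives $\rho_{x'}(\mu)\le\rho_x(\mu)$, and in case of equality the valuations $\xi_{\mu,\rho_x(\mu)}$ of the two lifts agree. These points are dense, so these valuations determine $F^\bullet$. Finally, a lift with a solvable piece is not maximal, by \ref{prep}.
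\end{proof}

We call $F^\bullet$ the \emph{canonical filtration} of $I$. Its description by maximality shows that it does not depend on the chart.

\begin{parag}\label{blow}
For any lift $x$, consider the polytope
$$\Pi'=\{(\mu,\sigma):\mu\in\Pi,\ 0\le\sigma\le\rho_x(\mu)/\ell\},$$
and let $s$ be the monomial $\sigma$. The algebra $\bigoplus_{j\in\Z}F^{j/\ell}s^{-j}$ is the base change of
$$\cO[\Pi][x]\longrightarrow\cO[\Pi'][X],\qquad x_i\mapsto s^{\ell w_i}X_i.$$
So it is defined over a finite extension and has a chart with polytope $\Pi'$. The \emph{weighted blow up} is the complement, in its spectrum, of the common zeros of the elements of degree $j>0$. The \emph{transform} of $I$ is $I'=s^{-\ell}I$.
\end{parag}

\begin{proposition}\label{drop}
A lift is prepared if and only if $I'$ has cost greater than $|w|$ at all homogeneous primes of the weighted blow up over the closed point.
\end{proposition}

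\begin{proof}
Such a prime belongs to the stratum of a face of $\Pi'$ lying over interior points of $\Pi$. This is not the bottom face. There $s$ is a unit, so $X$ and all the monomials of positive degree would vanish.

The stratum of $\Pi'$ itself is $\Spec Z[X]$ without the locus $X=0$, and $I'$ restricts to $J$. The cost exceeds $|w|$ by lemma \ref{rigid}(1) and (2).

The other faces lie in the graph of $\rho_x/\ell$. Let $\mu$ be a rational point below the relative interior of one of them. After a smooth surjection of tori and the substitution $x=s^{\ell w}X$, the restriction of $I'$ is generated by $H_\mu$ in $Z[\chi^{\pm1},s^{\pm1}][x]$. If the cost is at most $|w|$ at some prime, then $H_\mu$ is solvable by lemma \ref{rigid}(2), and some piece is solvable by lemma \ref{face}. Conversely, a solution $g$ of $H_q$ gives such a prime on the section $x=g(0)$.
\end{proof}

\section{Semistable reduction}\label{s4}

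\subsection{The algorithm}

\begin{definition}\label{model}
A \emph{graded model} of a smooth projective $C$-variety is a flat projective $\cO$-model $Y$, with a finitely presented $\Z^b$-graded algebra $\cA$ such that $\cA_0=\cO_Y$ and:
\begin{enumerate}
\item locally on $Y$, the degrees of the homogeneous units form a subgroup of finite index;
\item there are global homogeneous elements $s_1,\dots,s_b$, invertible on the generic fiber, whose degrees are a basis of $\Z^b$;
\item locally on $Y$, the scheme $\widetilde Y=\Spec\cA$ has a chart with homogeneous monomials.
\end{enumerate}
\end{definition}

These data descend to a finite extension of $K$, over which we take all local rings. By (1), the points $y\in Y$ correspond to the homogeneous primes $\tilde y$ of $\cA$, and $\dim\cO_{\widetilde Y,\tilde y}=\dim\cO_{Y,y}$. So the growth of $b$ does not affect our bounds on the dimension.

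Let $Y$ be a graded model of $\mathbb P^N_C$ and let $I\subset\cA$ be a homogeneous ideal of finite type. For $y$ in the special fiber, let $\iota(y)$ be the cost of $I$ at $\tilde y$. By lemmas \ref{strata} and \ref{generic}, the sets $\{\iota\ge t\}$ are open. By noetherianity and theorem \ref{opt}(3), $\iota$ takes finitely many values.

\begin{proposition}\label{step}
Suppose that $V(I)$ is smooth of codimension $c$ on the generic fiber, and that $\iota_0=\min\iota<\Phi$. Then the canonical filtrations at the points with $\iota(y)=\iota_0$ come from a filtration of $\cA$ by homogeneous ideals, trivial at the other points. Its weighted blow up is a graded model $Y'$, on which $I'$ has cost greater than $\iota_0$ everywhere. The morphism $Y'\to Y$ is the blow up of an ideal containing a power of $\pi$.
\end{proposition}

\begin{proof}
All these points have the same nonzero weights $w$, since the $a_m$ are independent over $\Q$. Let $y$ be one of them and let $A=\cO_{\widetilde Y,\tilde y}$. For the maximal function $\rho$ of theorem \ref{lift}, the inclusion $I\subset F^1$ is a finite system of polynomial equations in $x$ and in auxiliary coefficients. By Artin approximation \cite[Theorem 1.10]{Ar} it has a solution, close to a prepared lift, in a local ring $A'$ \'etale over $A$. This solution is a lift by theorem \ref{opt}(1), and it is prepared by theorem \ref{lift}.

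Every homogeneous prime of its weighted blow up specializes to one over the closed point, by properness of $\Proj$. By proposition \ref{drop} and lemma \ref{strata}, the cost of $I'$ exceeds $\iota_0$ at all those in the special fiber. Let $\p$ be a prime of the special fiber of $A'$. If $F^\bullet$ is trivial at $\p$, the blow up is locally a product with $\mathbb G_m$, so the cost at $\p$ exceeds $\iota_0$. Otherwise the weights $w$ are admissible on the stratum of $\p$, hence optimal by lemma \ref{strata}. Then $x$ is prepared at $\p$ by proposition \ref{drop}. In short,
\begin{itemize}
\item[$(**)$] $F^\bullet$ is the canonical filtration where the cost is $\iota_0$, and is trivial elsewhere.
\end{itemize}
The same argument applies after smooth base change, at primes of codimension at most $N$ in the special fiber. So the two pullbacks of $F^\bullet$ to $A'\otimes_AA'$ agree, and $F^\bullet$ descends to $A$. Likewise its pullbacks by the action and the projection $\mathbb G_m^b\times\widetilde Y\to\widetilde Y$ agree at the generic point of $\mathbb G_{m,k}^b\times\overline{\{\tilde y\}}$. So its ideals are generated by homogeneous elements.

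We can therefore choose the $x_i\in F^{w_i}$ homogeneous and defined over a neighborhood of $y$. They give the same filtration, by the argument of remark \ref{basic}(a). Over a smaller neighborhood they define a weighted blow up with a chart, and $I\subset F^1$. Its quotient by the torus is $\Proj\bigoplus_{j\ge0}(F^{j/\ell})_0$, which is proper over the neighborhood. The locus where $I'$ has cost at most $\iota_0$ is closed and misses the fiber over $y$. After shrinking it is empty, and $(**)$ holds on the neighborhood. Hence the local filtrations glue.

Put $Y'=\Proj\bigoplus_{j\ge0}(F^{j/\ell})_0$. This is the blow up of $(F^a)_0$ for a sufficiently divisible $a$. The weighted blow up is affine over $Y'$ and is graded by $\Z^{b+1}$. It satisfies (1) of definition \ref{model}, because some element of positive new degree is a unit at each point. It satisfies (2) with $s_{b+1}=s$, and (3) by \ref{blow}.
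\end{proof}

\begin{algorithm}\label{alg}
Let $X\subset\mathbb P^N_C$ be smooth of pure dimension $d$. Start with $Y=\mathbb P^N_\cO$, $b=0$, and the ideal $I$ of the closure of $X$.
\begin{enumerate}
\item If $\min\iota<\Phi$, apply proposition \ref{step}, replace $(Y,I)$ by $(Y',I')$, and repeat.
\item If $\min\iota\ge\Phi$, return the closure $\widetilde X$ of $X\times\mathbb G_m^b$ in $\widetilde Y$.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{stop}
The algorithm stops, and $\widetilde X$ defines a graded model of $X$.
\end{proposition}

\begin{proof}
Each step raises $\min\iota$, so the algorithm stops by theorem \ref{opt}(3). Conditions (1) and (2) of definition \ref{model} pass to $\widetilde X$. Let $\tilde y\in\widetilde X$ lie in the special fiber, and let $S$ be the local ring of its stratum in $\widetilde Y$. Suppose that the image of $I$ in $\m_S/\m_S^2$ has dimension $c'<c$. Then $c'$ weights equal to $1$, with the others equal to $1/2$, are admissible and cost less than $\Phi$. This is impossible. So $I$ contains $c$ elements which define near $\tilde y$ a subscheme of codimension $c$, smooth over the chart. This subscheme is normal and contains $\widetilde X$, which has the same dimension. The two coincide near $\tilde y$, and (3) follows.
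\end{proof}

\subsection{The main theorem}

\begin{lemma}\label{torus}
Let $(Y,\cA)$ be a graded model of $X$, defined over $K$. There is a normalized blow up $Y_1\to Y$, with center in the special fiber, such that $Y_1$ is Zariski locally smooth over the toric $\cO_K$-schemes of rational polytopes.
\end{lemma}

\begin{proof}
Fix $y$ in the special fiber, and let $\Lambda$ be the finite quotient of $\Z^b$ by the degrees of the homogeneous units near $y$. Let $P$ be the monoid of monomials of the chart. Lift a frame of the stratum at $\tilde y$ to homogeneous elements $x_1,\dots,x_e$. The elements of $P\times\mathbb N^e$ have classes in $\Lambda$. Each $s_j$ is a unit times a monomial of the chart, so $P$ already contains every class.

By Nakayama's lemma each $\cA_\gamma$ is generated at $y$, up to homogeneous units, by the monomials in $P\times\mathbb N^e$ of the class of $\gamma$. Let $P_1$ be the monoid of those of class zero. After multiplication by homogeneous units, chosen multiplicatively, its nontrivial elements generate $\m_y$. Its rank is $\dim\cO_{Y,y}$, the uniformizer is primitive in $P_1^{gp}$, and $k$ is perfect. So $Y$ is smooth at $y$ over the toric $\cO_K$-scheme of $P_1$. The cone of this scheme has vertical rays, and horizontal rays $e_1,\dots,e_e$ for the divisors $x_j=0$. We have to remove the latter from the boundary.

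By (2) of definition \ref{model}, each $\cA_\gamma$ is isomorphic to an ideal containing a power of $\pi$. Take finitely many $\gamma$ representing all classes at all points. Let $Y_1$ be the normalized blow up of the product of these ideals. Locally it is a toric modification, and its new rays are vertical.

Let $\tau$ be a maximal cone of the subdivision containing $e_j$. For each class $\gamma$ let $M_\gamma$ be the monomial of that class which is least on $\tau$. It does not involve $x_j$, because some monomial of the class does not. Let $\gamma_j$ be the class of $x_j$ and put $z=x_j/M_{\gamma_j}$. The dual cone of $\tau$ is generated by $P\times\mathbb N^e$ and by the quotients $M/M_\gamma$, with $M$ of class $\gamma$. Substituting $x_j=zM_{\gamma_j}$ in these generators shows that it is generated by $z$ and by its own elements vanishing on $e_j$. As $z$ has class zero and takes the value $1$ on $e_j$, the toric chart is a product with the affine line of $z$.

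So all horizontal rays split off as smooth factors. The remaining cone has only vertical rays, and is the cone over a polytope.
\end{proof}

A flat model over a discrete valuation ring is \emph{strictly semistable} if it is regular and its special fiber is a reduced divisor with normal crossings, all of whose components and intersections of components are smooth.

\begin{theorem}\label{main}
{\bf Semistable reduction.} Let $\cO_0$ be a discrete valuation ring with fraction field $K_0$ and residue characteristic $p>2^{2^{2d+8}}$. Let $X$ be a smooth projective $K_0$-variety of pure dimension $d$. Then there are a finite extension $K_0'$ of $K_0$, a discrete valuation ring $\cO_0'$ of $K_0'$ dominating $\cO_0$, and a projective strictly semistable $\cO_0'$-scheme with generic fiber $X\otimes K_0'$.
\end{theorem}

\begin{proof}
Embed $X$ in $\mathbb P^N$, which is possible because $K_0$ is infinite, and let $\mathcal X$ be its closure over $\cO_0$. Extend $\cO_0$ to a discrete valuation ring of an algebraic extension, with the same uniformizer and with algebraically closed residue field. Let $K$ be the completion of this extension.

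After a finite extension of $K$, proposition \ref{stop} and lemma \ref{torus} give a projective model of $X$ which is Zariski locally smooth over toric schemes of rational polytopes. These polytopes form a finite rational polyhedral complex. By the theorem of Knudsen, Mumford and Waterman \cite[Chapter III]{KKMS}, such a complex has a projective subdivision into simplices which are unimodular after multiplication by some integer. Take an extension $K'$ with this ramification index, normalize, and perform the blow up given by the subdivision. The result is strictly semistable \cite[Chapters II and IV]{KKMS}, \cite[\S10]{Ka}; see also \cite[\S1]{Sa}.

All our operations are base extensions, blow ups with centers in the special fiber, and finite modifications which are trivial on the generic fiber. The last ones are also blow ups of this kind. So the final model is the blow up of $\mathcal X\otimes\cO_{K'}$ along an ideal $\mathfrak a$ containing a power of $\pi$.

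The elements of $K'$ algebraic over $K_0$ are dense in $K'$. This follows from Krasner's lemma, and from $K''^{1/p}=k((t^{1/p}))$ for $K''=k((t))$. Hence some finite extension $K_0'\subset K'$ of $K_0$ contains a uniformizer of $K'$ and is such that $\mathfrak a$ and the components of the special fiber are defined over $\cO_0'=K_0'\cap\cO_{K'}$. Blow up $\mathfrak a$ over $\cO_0'$. This commutes with the faithfully flat extension $\cO_0'\to\cO_{K'}$. So the model obtained is regular, and its special fiber has the required form.
\end{proof}

\begin{remark}
The theorem leaves open the primes $p\le2^{2^{2d+8}}$, and we have not tried to optimize this bound. When $K_0$ has characteristic $p$, we do not claim that $K_0'/K_0$ is separable.
\end{remark}

\end{document}
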